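# THE MULTIPLICITY OF THE RUELLE ZETA-FUNCTION IN THE CENTRAL CRITICAL POINT FOR GENERIC METRICS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. For an open and dense set of Anosov metrics on a closed oriented manifold $X$ of any dimension, the order of the Ruelle zeta-function at $s=0$ is an explicit combination of Betti numbers. If the dimension is even and $\chi(X)\neq0$, it equals $(\dim(X)/2)\chi(X)$, the value found by Juhl for locally symmetric metrics. The analogous result holds for contact Anosov flows. This proves the conjecture of Cekić, Delarue, Dyatlov and Paternain in both its contact and its Riemannian form.

Let $X$ be a closed connected oriented manifold of dimension $n+1\ge2$. A Riemannian metric on $X$ is called *Anosov* if its geodesic flow $\Phi_t$ on the sphere bundle $S(X)$ is an Anosov flow. Every metric of negative curvature has this property. The Ruelle zeta-function is defined for large $\mathrm{Re}(s)$ by

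$$Z_R(s)=\prod_c(1-\exp(-sl_c))^{-1},\tag{1}$$

where $c$ runs over the prime periodic orbits and $l_c$ is the period. It extends meromorphically to $\mathbb C$ (see [7], [11]). We write $m_0$ for its order at $s=0$, counted negatively for a pole.

For a locally symmetric space of rank one and even dimension, Juhl [15] expressed $m_0$ as the integral of a secondary characteristic class and deduced that

$$m_0=(\dim(X)/2)\chi(X)\tag{2}$$

(see also [3]). Fried [10] had computed $m_0$ for hyperbolic manifolds of odd dimension. These results rest on harmonic analysis.

In variable curvature, Dyatlov and Zworski [8] proved (2) for all Anosov surfaces. Küster and Weich [19] studied the resonant 1-forms near hyperbolic metrics. Cekić, Delarue, Dyatlov and Paternain [4] showed that on a hyperbolic 3-manifold $m_0$ jumps from $2b_1-4$ to $b_1-4$ under generic small conformal perturbations. They conjectured a formula for generic contact Anosov flows, and for generic negatively curved metrics, in all dimensions. Humbert and Tao [14] proved that in each connected component of Anosov metrics the conjectured behaviour holds either on an open dense set or nowhere. This settles the component of a hyperbolic metric in dimension three.

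Our main result holds in every dimension and every component.

**Theorem 1.** *For a $C^\infty$-open and dense set of Anosov metrics on $X$,*

$$m_0=(-1)^{n+1}\sum_{k=0}^n(-1)^k(n+1-k)\,b_k(S(X)).\tag{3}$$

By the Gysin sequence, $b_k(S(X))=b_k(X)$ for $k\le n$, except that $b_n(S(X))=b_n(X)+1$ when $\chi(X)=0$. Poincaré duality then gives the following.

**Corollary 1.** *For an open and dense set of Anosov metrics on $X$, and hence for an open and dense set of metrics of negative curvature,*

$$m_0=\begin{cases}(\dim(X)/2)\chi(X),&\dim(X)\text{ even},\ \chi(X)\ne0,\\ -1,&\dim(X)\text{ even},\ \chi(X)=0,\\ -1-\sum_{k=0}^m(-1)^k(2m+1-2k)\,b_k(X),&\dim(X)=2m+1.\end{cases}$$

The second case does not occur on the manifolds considered in [15], and Hopf's conjecture predicts that it never occurs in negative curvature.

Theorem 1 follows from a statement about resonant forms. Let $\alpha$ be a contact form on a closed connected manifold $M$ of dimension $2n+1$, and put $\omega=d\alpha$. Assume that the Reeb field $Y$ generates an Anosov flow $\Phi_t$ with orientable stable and unstable bundles $E_s$, $E_u$. For metrics we take for $M$ the bundle $\pi:M\to X$ of cotangent rays, with the Liouville form of the metric.

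Let $E_u^*$ and $E_s^*$ be the annihilators of $\mathbb RY\oplus E_u$ and $\mathbb RY\oplus E_s$. Let $\mathcal L$ be the Lie derivative along $Y$. Denote by $\mathcal C^k$ the space of distributional $k$-forms with wave front set in $E_u^*$ that are killed by a power of $\mathcal L$, and put $\mathcal C_0^k=\mathcal C^k\cap\ker\iota_Y$. We call the contact form, or the metric, *regular* if

$$d\,\mathcal C_0^k=0\quad\text{for all }k.$$

In that case $\mathcal L=0$ on $\mathcal C$, so there are no Jordan blocks.

**Theorem 2.** *The regular metrics are open and dense among the Anosov metrics on $X$.*

**Theorem 3.** *The regular forms are open and dense among the contact forms on $M$ as above. For them (3) holds with $M$ in place of $S(X)$.*

Theorem 3 is Conjecture 1 of [4], and Theorem 2 contains the Riemannian version proposed there. Hyperbolic 3-manifolds with $b_1>0$ show that genericity cannot be dropped from these theorems. We do not decide whether (2) can fail for exceptional metrics in even dimension at least four.

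*On the proofs.* By the dichotomy of Humbert and Tao, one regular structure in each component suffices. If irregularity persists under perturbation, a first variation forces a product of a resonant and a coresonant form to vanish. We make a large deformation after which a periodic orbit acts by homotheties on $E_s$ and $E_u$. Near its homoclinic points, the product then rescales to a tensor product, which we show to be nonzero. For metrics, the first variation only gives the vanishing of a fibre integral, and we isolate one geodesic by averaging over a family of metrics.

Complete proofs follow. Since the case $n=1$ is in [8], we assume $n\ge2$.

*Known results.* A lower star denotes the coresonant spaces, defined with $E_s^*$ in place of $E_u^*$. We use the following facts.

(a) The resolvent $(\mathcal L+\lambda)^{-1}=\int_0^\infty e^{-\lambda t}\Phi_{-t}^*\,dt$ continues meromorphically as an operator $C^\infty\to\mathcal D'$. Its residue $\Pi$ at $0$ is a projector onto the finite-dimensional space $\mathcal C$. The pairing $\int\alpha\wedge u\wedge v$ between $\mathcal C_0^k$ and $\mathcal C_{0*}^{2n-k}$ is perfect ([7], [4, §2]).

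(b) Let $P_c$ be the linearized return map of a periodic orbit $c$ of multiplicity $j_c$. The functions

$$\zeta_k(s)=\exp\Big(-\sum_c\frac{e^{-sl_c}}{j_c}\frac{\operatorname{tr}\Lambda^kP_c}{|\det(1-P_c)|}\Big)$$

are entire and vanish at $0$ to order $\dim\mathcal C_0^k$. Moreover $m_0=(-1)^{n+1}\sum(-1)^k\dim\mathcal C_0^k$ ([7], [4, §2]).

(c) The complexes $(\mathcal C,d)$ and $(\mathcal C_*,d)$ compute the de Rham cohomology of $M$ [6, Theorem 2.1].

(d) Away from its poles, the resolvent depends continuously on $Y$. The total multiplicity of the resonances inside a circle free of resonances is locally constant ([5], [12]).

(e) A Reeb flow is Anosov if there is a smooth nondegenerate quadratic form $Q$ on $\ker\alpha$ with $\mathcal LQ>0$ [24].

(f) An Anosov metric has no conjugate points. Its bundles $E_u,E_s$ are the graphs of continuous symmetric solutions $U^+>U^-$ of $\dot U+U^2+\mathcal R=0$, where $\mathcal R$ is the Jacobi operator ([9], [17]).

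We use freely the continuity of pull-backs, products and push-forwards in the spaces $\mathcal D'_\Gamma$ of [13, Chapter 8]. We also need this standard consequence of the two-constants theorem.

(g) Let subharmonic functions $h_j$ on a plane domain be locally uniformly bounded above. If $h_j\to-\infty$ at each point of a segment, then $h_j\to-\infty$ locally uniformly.

*A criterion for regularity.* For $k\le n$ let $P^k\subset\mathcal C_0^k$ be the space of primitive forms, defined by $\omega^{n-k+1}\wedge u=0$. The Lefschetz decomposition gives $\mathcal C_0=\bigoplus_{j\le n-k}\omega^jP^k$.

Call $u\in P^k$ *harmonic* if $du=0$. Then $u$ is invariant, and $\alpha\wedge\omega^{n-k}\wedge u$ is closed. Let $K_1^k$ be the space of harmonic $k$-forms that are exact. Let $K_2^k$ be the space of those for which $\alpha\wedge\omega^{n-k}\wedge u$ is exact. Put $\beta=\sum_{k\le n}b_k(M)$.

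**Lemma 1.** (i) *We have $\dim\mathcal C_0^n+\dim\mathcal C_0^{n-1}\ge\beta$, with equality exactly when $\alpha$ is regular. Regularity is an open condition and implies (3) for $M$.*

(ii) *If $\alpha$ is not regular, then $K_i^k\neq0$ and $K_{i*}^k\ne0$ for some $i\in\{1,2\}$ and $1\le k\le n$.*

*Proof.* The algebra is that of Rumin [20] and Tseng and Yau [22]. For $u\in\mathcal C_0$ write $du=d_0u+\alpha\wedge\mathcal Lu$. The operator $d_0$ commutes with $\omega$ and $\mathcal L$, and $d_0^2=-\omega\mathcal L$. On $P^k$ it has the form $\partial_++\omega\partial_-$ with $\partial_\pm:P^k\to P^{k\pm1}$, where $P^{n+1}=0$. Hence

$$\partial_\pm^2=0,\qquad \partial_+\partial_-+\partial_-\partial_+=-\mathcal L\ \text{ on }P^k,\ k<n.\tag{4}$$

(i) On $\mathcal C=\mathcal C_0\oplus\alpha\wedge\mathcal C_0$ we have

$$d=\begin{pmatrix}d_0&\omega\\ \mathcal L&-d_0\end{pmatrix}.$$

By (c),

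$$\beta=\dim\mathcal C_0-\operatorname{rk}d\le\dim\mathcal C_0-\operatorname{rk}\omega=\dim\mathcal C_0^n+\dim\mathcal C_0^{n-1}.$$

Equality forces $\operatorname{im}d_0\subset\operatorname{im}\omega$ and $\ker\omega\subset\ker d_0$. These inclusions give $\partial_+=0$ and $\partial_-=0$, and equality of the ranks then gives $\mathcal L=0$.

Conversely, if $\alpha$ is regular, then equality holds and $P^k\cong H^k(M)$. Formula (3) follows from (b), and openness from (d).

(ii) A closed element of $\mathcal C^k$, $k\le n$, of the form $\alpha\wedge a+\omega\wedge b$ with $a,b\in\mathcal C_0$ equals $d(\alpha\wedge b)$. Indeed, the difference is a closed form $\alpha\wedge a'$ with $a'\in\mathcal C_0^{k-1}$, so $\omega\wedge a'=0$ and $a'=0$. Projecting $d\mathcal C^{k-1}$ to $P^k$, we obtain

$$\dim d\mathcal C^{k-1}=\dim\mathcal C_0^{k-2}+\dim\partial_+P^{k-1}.$$

The complexes $\mathcal C$ and $\mathcal C_*$ have the same dimensions and the same cohomology. So $\partial_+$ has the same ranks on both.

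By Stokes' theorem, the transpose of $\partial_\pm$ under the perfect pairings $\int\alpha\wedge\omega^{n-k}\wedge u\wedge v$ is the coresonant $\partial_\mp$, up to sign. Thus $\partial_-$, $\partial_+\partial_-$ and $\partial_-\partial_+$ also have the same ranks on both sides. Consequently each of the spaces

$$\operatorname{im}\partial_+\cap\ker\partial_-,\qquad\operatorname{im}\partial_-\cap\ker\partial_+\tag{5}$$

has, in each degree, the dimension of its coresonant counterpart.

By (4), these spaces consist of harmonic forms. The first lies in $K_1$, by the observation above applied to $\partial_+f-df$. The second lies in $K_2$, because

$$d(\alpha\wedge\omega^{n-k-1}\wedge f)=-\alpha\wedge\omega^{n-k}\wedge\partial_-f,\qquad f\in P^{k+1}.$$

Suppose that $\partial_+f\ne0$ or $\partial_-f\neq0$ for some $f$, and continue to apply the two operators alternately. By (4) and the nilpotence of $\mathcal L$ we reach zero. The last nonzero form lies in one of the spaces (5).

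If instead $\partial_\pm=0$, then $\mathcal L\ne0$ on $P^n$ and on $P_*^n$. A nonzero form $u=\mathcal Lf$ with $\mathcal Lu=0$ is then harmonic, and $\alpha\wedge u=df$.

Finally, harmonic functions are constant, so $K_i^0=0$. ∎

For metrics the next lemma is [14, Theorem 5]. We give a proof that also covers contact forms. Its treatment of periodic orbits follows [16].

**Lemma 2.** *If a connected component of Anosov metrics, or of Anosov contact forms, contains a regular element, then the regular elements are dense in it.*

*Proof.* Join a given element to a regular one by a path. Approximate the path by a polynomial path with real-analytic coefficients and parameter $\tau\in[0,1]$. Its endpoint is still regular. By Lemma 1, the regular parameters are those at which the coefficient of $s^\beta$ in $\zeta_n\zeta_{n-1}$ is nonzero. It therefore suffices to show that $\zeta_k$ is analytic in $(\tau,s)$.

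Fix $\tau_0$. Cut a periodic orbit $c$ into $m\asymp l_c$ pieces by analytic transversals of uniform size. The transition maps $F_i$ and the transition times extend holomorphically to uniform complex neighbourhoods. By hyperbolicity, the linearization of the cyclic system $z_{i+1}=F_i(\tau,z_i)$ has an inverse bounded in the supremum norm, uniformly in $c$.

The implicit function theorem continues $c$ over a complex disc about $\tau_0$ that is independent of $c$. On this disc

$$|l_c(\tau)-l_c|\le l_c/2,\qquad\|P_c(\tau)\|\le C^m,\qquad|\det(1-P_c(\tau))|\ge C^{-m}.$$

The last bound holds because this is, up to sign, the determinant of the linearized system. The number of periodic orbits grows at most exponentially. Hence $\zeta_k$ is holomorphic and bounded for $\tau$ in the disc and $s$ near a large real $s_0$.

Write $\zeta_k=\sum a_j(\tau)(s-s_0)^j$. For real $\tau$ this series is entire in $s$. By (g), applied to $j^{-1}\log|a_j|$, it converges locally uniformly for all $\tau$ in the disc and all $s$. ∎

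*Dependence on parameters.* Let $\alpha_\tau$ be a smooth family, with $\tau$ near $0$ in a Euclidean space, along which $\dim\mathcal C$ is constant. The flows combine to a flow on the product of the parameter space with $M$. We write covectors there as $(\zeta,\xi)$. Forms and pull-backs are always taken for fixed $\tau$.

By hyperbolicity there is a unique bounded section $V_i$ of $TM/\mathbb RY_\tau$ such that $\partial_{\tau_i}+V_i$ is invariant modulo $Y_\tau$. It describes the displacement of orbits under structural stability. It is continuous, and

$$|V_i|\le C\sup|\partial_{\tau_i}Y_\tau|.\tag{6}$$

**Lemma 3.** *For a smooth form $w$, the family $\Pi_\tau w$, regarded as a distribution on the product, has wave front set in*

$$\tilde E_u^*=\{(\zeta,\xi):\ \xi\in E_u^*,\ \zeta_i=-\xi(V_i)\text{ for all }i\}.$$

*In particular it depends smoothly on $\tau$. The same holds for coresonant forms, with $\tilde E_s^*$ defined from $E_s^*$.*

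*Proof.* We may suppose that the parameter space is a torus and that all $\alpha_\tau$ are close to $\alpha_0$. Under the lifted flow $\tilde\Phi_t$, the bundle $\tilde E_u^*$ contracts exponentially in backward time. The complementary invariant bundle $F=\{\xi\in E_s^*\oplus\mathbb R\alpha_\tau\}$ grows at most linearly in forward time, since $|\dot\zeta|\le C|\xi|$. So, uniformly on a closed cone disjoint from $\tilde E_u^*$, the direction of $\tilde\Phi_{-T}\eta$ tends to $F$, and $|\tilde\Phi_{-T}\eta|\ge|\eta|/(CT)$ for large $T$.

Let $\|\Phi_{-t}^*\|_{L^2}\le Ce^{C_0t}$, let $\lambda>C_0$, and put $f=(\mathcal L+\lambda)^{-1}w\in L^2$. Let $A$ be a pseudodifferential operator of order zero, microlocally zero near $\tilde E_u^*$ and equal to the identity near $F$. The form $f-e^{-\lambda T}\Phi_{-T}^*f$ is smooth. Thus for large $T$ we have

$$Af=\mathcal KAf\quad\text{modulo }C^\infty,\qquad\mathcal K=e^{-\lambda T}A\Phi_{-T}^*.$$

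By Egorov's theorem, the essential norm of $\mathcal K$ on $H^N$ is at most $Ce^{(C_0-\lambda)T}(CT)^N$. Given $N$, take $T$ large and remove the low frequencies from $\mathcal K$. This changes $\mathcal K$ by a smoothing operator and makes it a contraction on both $L^2$ and $H^N$. Hence $Af\in H^N$ for all $N$, and $WF(f)\subset\tilde E_u^*$.

By (d), for $\tau$ near $0$ the distribution $f$ is holomorphic in $\lambda$ on a domain containing a small circle about $0$ and a real segment beyond $C_0$. Take a cutoff $\chi$ and a sequence $\eta_j\to\infty$ in a closed cone that avoids $\tilde E_u^*$ over $\operatorname{supp}\chi$. Apply (g) to $\log|\widehat{\chi f}(\eta_j)|/\log|\eta_j|$. This gives rapid decay, uniformly on the circle. Integration over the circle proves the lemma. ∎

Let $\mathcal N\subset M$ be open with $\overline{\mathcal N}\ne M$. In the metric case let it be the preimage of an open subset of $X$. Let $\mathcal Z$ be a small convex neighbourhood of a given structure among those that agree with it on $\mathcal N$.

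Choose a nonempty open subset of $\mathcal Z$ on which $\dim\mathcal C$ is constant. There $\mathcal C$ has local frames $\Pi w_j$, and the spaces $K_i^k$ are cut out by continuously varying linear equations. On a smaller nonempty open set $\mathcal Z'$ their dimensions are constant too. Along any finite-dimensional family in $\mathcal Z'$, each element of $K_i^k$ then extends to a smooth section satisfying the bound of Lemma 3.

The next lemma extends the first variation formula of [4] to all degrees.

**Lemma 4.** *At a point of $\mathcal Z'$, let $u\in K_i^k$ and $v\in K_{i*}^k$. Put $W=\alpha\wedge\omega^{n-k}\wedge u\wedge v$. In the contact case $W=0$ outside $\overline{\mathcal N}$. In the metric case $\pi_*W=0$ outside $\pi(\overline{\mathcal N})$.*

*Proof.* Let $\alpha_\tau=e^{\tau a}\alpha$ with $a$ supported outside $\overline{\mathcal N}$. In the metric case $a$ is a function on $X$, and the metric is $e^{2\tau a}g$. Extend $u$ to a section $u_\tau$ of $K_i^k$. Both integrals

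$$\int\alpha_\tau\wedge\omega_\tau^{n-k}\wedge u_\tau\wedge v,\qquad\int\alpha\wedge\omega^{n-k}\wedge u_\tau\wedge v$$

pair a closed form with an exact form. By (c), the primitives can be chosen resonant or coresonant, so both integrals vanish. Now $\alpha_\tau\wedge\omega_\tau^{n-k}=e^{(n-k+1)\tau a}\alpha\wedge\omega^{n-k}$. Subtracting, dividing by $\tau$ and letting $\tau\to0$ gives $\int aW=0$. ∎

*A homothetic periodic orbit.* We first record a perturbation lemma of the type proved in [18].

**Lemma 5.** *The linearized transition map along a short orbit segment can be changed into any nearby symplectic map by a $C^\infty$-small perturbation that preserves the segment. The perturbation can be supported near any interior point of the segment, or of its projection to $X$ in the metric case.*

*Proof.* For contact forms, add $H\,dt$ to $\alpha$ in a flow box, with $H$ quadratic in the transverse variables near the segment.

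For metrics, use Fermi coordinates $(t,q)$. Add a cutoff of

$$\langle Q(t)q,q\rangle dt^2+2\langle\Omega(t)q,dq\rangle dt,$$

with $Q$ symmetric and $\Omega$ skew. To first order, the Hamiltonian of the Jacobi equation changes by $-\frac12\langle Qq,q\rangle-\langle\Omega q,p\rangle$.

The first variations of the transition map form a linear space of quadratic functions on the Jacobi fields $(q(t),p(t))$. For constant $Q,\Omega$ this space contains $\langle Qq(t),q(t)\rangle$, $\langle\Omega q(t),p(t)\rangle$ and their $t$-derivatives. Since $q'=p$ and $p'=-\mathcal Rq$, it contains all quadratic functions. The submersion theorem finishes the proof. ∎

Call a periodic orbit $c$ *homothetic* if a transversal $\Sigma$ has coordinates $(x,y)\in\mathbb R^n\times\mathbb R^n$ with the following properties. An iterate of the return map is

$$D(x,y)=(\mu x,\mu^{-1}y),\qquad0<\mu<1,$$

and $\omega|_\Sigma=\sum a_{ij}dx_i\wedge dy_j$ with $(a_{ij})$ the identity on both axes.

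A *transition* is the germ of a holonomy map $\Theta$ of $\Sigma$, following a homoclinic orbit from a point $(0,y_\Theta)$ to a point $(x_\Theta,0)$. Its differential lies in $Sp(2n,\mathbb R)$. The $y$-component of the differential is

$$B_\Theta(dy-S_\Theta\,dx),$$

where $B_\Theta$ is invertible and $S_\Theta$ is the symmetric matrix whose graph is $E_s$. Put $G=\mathbb R_+\cdot SO(n)$.

**Lemma 6.** *Every component contains a structure with a homothetic orbit. In the metric case one can also arrange transitions $\Theta_0,\dots,\Theta_5$, with matrices $B_l=B_{\Theta_l}$, such that $B_0$ is not conformal, $B_1,\dots,B_5$ are conformal, and the closed semigroup generated by $B_1,\dots,B_5,\mu^{\pm1}$ contains $G$.*

*Proof.* We use the logarithmic cutoffs of Gromov's local flexibility lemma (see [1]). Let $\rho$ be the distance to a point or a curve. For each $\delta>0$ there is a function $\chi(\rho)$ with values in $[0,1]$, equal to $1$ near $0$ and supported in $\rho<\delta$, such that $|\rho\chi'|+|\rho^2\chi''|\le\delta$. If $h=O(\rho^2)$ is a smooth tensor, then

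$$\|\chi h\|_{C^1}=O(\delta),\qquad\partial^2(\chi h)=\chi\,\partial^2h+O(\delta).\tag{7}$$

*Contact forms.* Let $Q_0$ be a Riemannian metric on $M$, and put $Q=\int_0^T(\Phi_t^*Q_0-\Phi_{-t}^*Q_0)dt$. For large $T$ we have $\mathcal LQ>0$ on $\ker\alpha$. It follows that $Q>0$ on $E_u$ and $Q<0$ on $E_s$.

Along a prime periodic orbit $c$, choose a symplectic frame adapted to $E_s\oplus E_u$ and corresponding coordinates $(t,x,y)$. Put $\vartheta=\frac12(x\cdot dy-y\cdot dx)$. The form $\alpha-dt-\vartheta$ and its differential vanish along $c$. After adding to $t$ a function quadratic in $(x,y)$, we therefore have $\alpha=dt+\vartheta+O(\rho^2)$.

The form $\alpha'=(1-\kappa\,x\cdot y)dt+\vartheta$ has Reeb field $Y'=\partial_t-\kappa x\partial_x+\kappa y\partial_y$. Along $c$, on $\ker\alpha$,

$$\mathcal L_{Y'}Q=\partial_tQ+2\kappa(Q|_{E_u}-Q|_{E_s}),$$

which is positive for large $\kappa$. Consider the forms $\alpha+s\chi(\alpha'-\alpha)$, $0\le s\le1$. By (7), their Reeb fields have 1-jets within $O(\delta)$ of convex combinations of those of $Y$ and $Y'$. They are Anosov by (e), and for $s=1$ the orbit $c$ is homothetic.

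*Metrics.* Let $c$ be a shortest noncontractible closed geodesic. It is simple. By a small perturbation with the term $\Omega$ of Lemma 5, we make its holonomy of finite order.

The mean $U$ of $U^\pm$ satisfies $\dot U+U^2+\mathcal R=-\frac14(U^+-U^-)^2$. Approximate $U$ by a smooth field, uniformly together with its derivative along the flow. For large $\kappa$ we then have

$$\dot U+U^2+\mathcal R<0,\qquad\dot U+U^2-\kappa^2<0.\tag{8}$$

Conversely, the first inequality implies the Anosov property by (e), since for a normal Jacobi field $J$

$$\langle J,J'-UJ\rangle'=|J'-UJ|^2-\langle(\dot U+U^2+\mathcal R)J,J\rangle.$$

Regard $U$ as a fixed field of bilinear forms on the hyperplanes $\ker\xi$, $[\xi]\in M$. Then $\dot U+U^2$ depends only on the 1-jet of the metric.

In normal coordinates about a point, or Fermi coordinates about a geodesic, let $g'$ be the standard metric of curvature $-\kappa^2$. Then $g'-g=O(\rho^2)$. By (7), the curvature of $g+s\chi(g'-g)$ is within $O(\delta)$ of a convex combination of the two curvatures. So (8) persists for small $\delta$. The central geodesic, or the geodesics through the central point, remain geodesics. Nothing changes near parts of the centre where $g$ already has curvature $-\kappa^2$.

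Apply this first along $c$. Use the two ideal endpoints of a hyperbolic geodesic as coordinates $x,y$. After a constant rescaling they exhibit $c$ as a homothetic orbit.

Next choose six distinct geodesics homoclinic to $c$. Outside a thin tube about $c$ they form finitely many arcs with finitely many crossings. Apply the deformation at the crossings, and then along the remaining disjoint arcs. Now all six geodesics have neighbourhoods of constant curvature. Their transitions are induced by Möbius maps, so the $B_l$ are conformal.

After renumbering, $B_1B_2$ and $B_3B_4$ lie in $G$. The pairs that generate a dense subgroup of the compact connected group $G/\mu^{\mathbb Z}$ are dense [21], and a closed subsemigroup of a compact group is a group. Each of the six geodesics has a segment outside the tube that it traverses once and that the others miss. Lemma 5 therefore lets us adjust $B_1$, $B_3$ and $B_0$ as required. ∎

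Fix such a structure. Let $\mathcal N$ be a thin neighbourhood of $c$, and in the metric case also of the six geodesics. We take $\Sigma$ so small that the orbit segments defining $D$ lie in $\mathcal N$. Define $\mathcal Z$ and $\mathcal Z'$ as above. Call a transition *free* if its orbit leaves $\overline{\mathcal N}$.

**Lemma 7.** *On a residual subset of $\mathcal Z$, the pairs $(y_\Theta,d\Theta)$ of the free transitions are Zariski dense in $\mathbb R^n\times Sp(2n,\mathbb R)$, and so are the pairs $(x_\Theta,d\Theta)$.*

*Proof.* Consider the space of polynomial functions of degree at most $m$ that vanish on all the pairs $(y_\Theta,d\Theta)$. It is cut out by finitely many transitions. These persist under perturbation, so its dimension is upper semicontinuous.

Suppose that it contains $P\ne0$. The flow is transitive, so the points $y_\Theta$ of free transitions are dense near $0$. Choose one on a new orbit, with $P(y_\Theta,\cdot)\not\equiv0$. Apply Lemma 5 outside $\overline{\mathcal N}$, on a segment traversed once and missed by the finitely many orbits already used. We obtain $P(y_\Theta,d\Theta)\ne0$, so the dimension drops.

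Thus the dimension is zero on an open dense set. Intersect over $m$, and argue in the same way for $x_\Theta$. ∎

*Rescaling of harmonic forms.* Let $u$ be a harmonic resonant $k$-form and $v$ a harmonic coresonant $k$-form. Restrict them to $\Sigma$, and extend them and $\omega$ by $D$-invariance to a neighbourhood of the two entire axes. Let $u_0$ be the pull-back of $u$ to $\{y=0\}$, and $v_0$ that of $v$ to $\{x=0\}$. These are closed forms on $\mathbb R^n$. They are invariant under dilation by $\mu$, and hence tempered.

**Lemma 8.** *For a structure as in Lemma 7, $u\ne0$ implies $u_0\ne0$, and $v\ne0$ implies $v_0\ne0$.*

*Proof.* By symmetry we treat only $u$. Near $y=0$ it is a smooth function of $y$ with values in distributions of $x$. Write its Taylor series as

$$\sum u_{\gamma IJ}(x)\,y^\gamma\,dx^I\wedge dy^J.$$

We first show that this series is not zero; this is related to the full support theorem of [23]. Otherwise all derivatives of the coefficients of $u$ restrict to zero on the weak stable manifold of $c$, which is dense.

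Let $\Delta$ be a small $n$-disc tangent to a thin cone about $E_s$, and pair the coefficients of $u$ on $\Delta$ with a test function. By invariance this equals a pairing on $\Phi_{-T}\Delta$. Cover the latter by $O(e^{CT})$ discs of fixed size. The transported test functions have $C^j$-norms at most $C_je^{CT}$, with $C$ independent of $j$, because $\Phi_T$ contracts these discs.

By the inclination lemma, each disc is within $C_je^{-\lambda T}$ in $C^j$ of a disc in the weak stable manifold of $c$. Here $\lambda>0$ is independent of $j$. Taylor's formula of order $N$, in the displacement between the two discs, bounds the pairing by $C_Ne^{(2C-N\lambda)T}$. So the pairing is zero. Locally $M$ is smoothly foliated by such discs $\Delta$, and we get $u=0$, a contradiction.

Let $m$ be the least value of $|\gamma|+2|J|$ with $u_{\gamma IJ}\ne0$. For $a\in\mathbb R^n$ put

$$u^a=\sum_{|\gamma|+2|J|=m}a^\gamma\,u_{\gamma IJ}(x)\,dx^I\wedge dy^J.$$

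This is the leading term of the pull-back of $u$ by $(x,y)\mapsto(x,\epsilon a+\epsilon^2y)$. Hence it is primitive for $\sum dx_i\wedge dy_i$.

Suppose that $u_0=0$. For a transition $\Theta$, the pull-back of $u$ to $\Theta^{-1}\{y=0\}$ then vanishes. This manifold is a graph $y=y_\Theta+h(x)$ with $h(x)=S_\Theta x+O(|x|^2)$. For $\epsilon=\mu^j$, its image under $D^{-j}$ is the graph $y=\epsilon y_\Theta+\epsilon h(\epsilon x)$. Pull $u$ back to this graph and take the coefficient of $\epsilon^m$. We obtain

$$\sum_{|\gamma|+2|J|=m}y_\Theta^\gamma\,u_{\gamma IJ}(x)\,dx^I\wedge(S_\Theta dx)^J=0.$$

The matrix $S_\Theta$ is a rational function of $d\Theta$. By Lemma 7, the identity holds with $(y_\Theta,S_\Theta)$ replaced by any vector $a$ and any symmetric matrix.

Thus $u^a$, paired with any test function of $x$, is a constant primitive form that vanishes on all Lagrangian subspaces. Such forms make up a proper invariant subspace of the irreducible $Sp(2n,\mathbb R)$-module of primitive $k$-forms. So $u^a=0$ for all $a$, contrary to the choice of $m$. ∎

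Now take any transversal at a homoclinic point, with coordinates $w$ centred at that point. Let $\Theta^-$ and $\Theta^+$ be the backward and forward holonomies to $\Sigma$, near points of the $y$-axis and the $x$-axis respectively. Let $\ell_-$ be the $x$-component of $d\Theta^-(0)$, and $\ell_+$ the $y$-component of $d\Theta^+(0)$. Their kernels are $E_u$ and $E_s$.

Put $\delta_\theta w=\theta w$. For $\theta=\mu^j\to0$ we have, in $C^\infty$ on compact sets,

$$D^{-j}\Theta^-\delta_\theta\to(\ell_-,0),\qquad D^j\Theta^+\delta_\theta\to(0,\ell_+).\tag{9}$$

By invariance,

$$\delta_\theta^*u\to\ell_-^*u_0,\qquad\delta_\theta^*v\to\ell_+^*v_0.\tag{10}$$

The convergence holds in $\mathcal D'_\Gamma$ for every conic neighbourhood $\Gamma$ of the pulled-back wave front bound. It also holds with parameters, if the family preserves the homoclinic orbit. Let $\omega_0$ be the value of $\omega$ at $w=0$, and define

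$$\mathsf w=\omega^{n-k}\wedge u\wedge v,\qquad\mathsf w[f]=\omega_0^{n-k}\wedge\ell_-^*u_0\wedge\ell_+^*f.$$

Then

$$\mathsf w_\theta:=\theta^{-2(n-k)}\delta_\theta^*\mathsf w\longrightarrow\mathsf w[v_0].\tag{11}$$

*Proof of Theorem 3.* By Lemmas 1 and 2, it suffices to show that a form in $\mathcal Z'$ satisfying Lemma 7 is regular. Suppose that it is not. Lemmas 1, 4 and 8 give $u,v$ with $u_0,v_0\ne0$ and $W=0$ outside $\overline{\mathcal N}$.

For a free transition $\Theta$, invariance gives $\mathsf w=0$ near $(0,y_\Theta)$. So $\mathsf w[v_0]=0$ there. In the symplectic coordinates $x$ and $y'=y-S_\Theta x$ on the tangent space, $\ell_-=x$ and $\ell_+=B_\Theta y'$. Hence

$$u_0(x)\cdot(B_\Theta^*v_0)(y')=0,$$

where the dot is the standard bilinear form on $\Lambda^k\mathbb C^n$.

Let $U,U'\ne0$ be values of $u_0,v_0$ on test functions. Then $U\cdot B_\Theta^*U'=0$ for all free $\Theta$. This is a polynomial equation in $d\Theta$. It is nontrivial, since $\Lambda^k\mathbb C^n$ is irreducible under $GL(n,\mathbb R)$. This contradicts Lemma 7. ∎

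*Proof of Theorems 1 and 2.* Again it suffices to show that a metric $g\in\mathcal Z'$ satisfying Lemma 7 is regular. Suppose that it is not, and fix a nonzero space $K=K_i^k$.

*Step 1. A family of metrics.* Let $\gamma$ be a homoclinic geodesic through a point $o=\gamma(0)$ outside $\pi(\overline{\mathcal N})$, chosen so that $\gamma$ crosses a small ball about $o$ only once. Put $\nu_0=\dot\gamma(0)$. We shall use metrics

$$g_\tau=\exp\Big(2\sum\tau_ia_i\Big)g.$$

The $a_i$ will vanish near $o$ and on $\pi(\overline{\mathcal N})$, and will vanish to second order along $\gamma$. They are chosen in Steps 2 and 3.

Let $u$ be a nonvanishing smooth section of $K$ over this family. Let $\sigma$ be the antipodal map of the fibres, and put $v=\sigma^*u$. Since $\sigma^*\alpha=-\alpha$, the form $v$ lies in $K_*$. Both $W$ and $\alpha\wedge\omega^n$ are multiplied by $(-1)^{n+1}$ under $\sigma$. So $W$ is even as a density. By Lemma 4, $\pi_*W=0$ near $o$ for all small $\tau$.

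Take Fermi coordinates $(t,q)$ along $\gamma$, and represent nearby cotangent rays by $dt+p\cdot dq$. We apply (9)–(11) on the transversal $\{t=0\}$, with $w=(q,p)$. There we also have the $\tau$-dependent linear coordinates $x=\ell_-w$ and $y=\ell_+w$.

For $0\le l\le5$ and $\theta\in\mu^{\mathbb Z}$, let $f_{l,\theta}$ be the pull-back of $v_0$ by $y\mapsto y_{\Theta_l}+\theta y$. By dilation invariance it is also the pull-back by the translation $y\mapsto y+y_{\Theta_l}/\theta$. From (10), applied to $\Theta_l$, we get

$$f_{l,\theta}\to B_l^*v_0\quad(\theta\to0),\qquad f_{l,\theta}\to v_0\quad(\theta\to\infty).\tag{12}$$

Let $CO(n)$ be the linear conformal group. The set $\mathcal E=CO(n)\cup CO(n)B_0CO(n)$ is compact modulo $\mu^{\mathbb Z}$. Let $\mathcal F$ consist of the forms $E^*v_0$ and $E^*f_{l,\theta}$ with $E\in\mathcal E$. It is invariant under dilations by $\mu^{\mathbb Z}$.

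The maps $D$ and $\Theta_l$ do not depend on $\tau$. Hence, by (9), on any fixed ball the members of $\mathcal F$ are pull-backs of $v$ by a precompact family of maps. These maps are uniformly transverse to $E_s$, and they depend neither on $\tau$ nor on the $a_i$.

*Step 2. Directions near $\nu_0$.* At $\tau=0$, the projection of $V_i$ along a geodesic is the bounded normal solution of $J''+\mathcal RJ=\nabla^\perp a_i$. For a unit vector $\nu$ at $o$ and $0\ne\xi\perp\nu$, this gives

$$\xi(V_i)=\int_{\mathbb R}\langle Z(s),\nabla a_i(\gamma_\nu(s))\rangle\,ds.\tag{13}$$

Here $Z$ is the exponentially decaying solution of $Z''+\mathcal RZ=\xi\delta_0$ along the geodesic $\gamma_\nu$, with $\delta_0$ the Dirac mass. By (f), $Z$ has no zeros.

Let $Q_i$ be a basis of the symmetric matrices. Our first group of functions is

$$a_i=\chi_0(t)\chi_1(q/r)\langle Q_iq,q\rangle.$$

Here $\chi_1$ is a cutoff equal to $1$ near $0$, and $\chi_0\ge0$ has integral $1$ and is concentrated near a small $t_0\ne0$. Denote the corresponding components of $\zeta$ by $\zeta'$.

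Since $\|a_i\|_{C^1}=O(r)$, (6) gives $|V_i|=O(r)$. By Lemma 3 and Step 1, the forms $\mathsf w[f]$, $f\in\mathcal F$, are bounded in $\mathcal D'_\Gamma$ for $|w|<3$ and small $\tau$. Here, in the coordinates $(\tau,x,y)$,

$$\Gamma=\{(\zeta,\xi_x,\xi_y):\ |\zeta'|\le C_1r\,|(\xi_x,\xi_y)|\},$$

and $C_1$ is independent of $r$. After doubling $C_1$, the same holds for the $\mathsf w_\theta$ with $\theta$ small.

We compute $d(\xi\cdot q)$ in these coordinates, at $\tau=0$ and $w=(0,p)$. Let $J$ be the Jacobi field along $\gamma$ with $J(0)=0$ and $J'(0)=p$. Holding $x$ and $y$ fixed means that the $\tau_i$-derivative of $J$ decays in both time directions. This derivative solves the Jacobi equation with right side $2\chi_0Q_iJ$. Therefore

$$\zeta_i=2\int\chi_0(t)\langle Z(t),Q_iJ(t)\rangle\,dt.$$

Both $Z(t_0)$ and $J(t_0)$ are nonzero if $\xi,p\neq0$. For $\chi_0$ sufficiently concentrated we obtain $|\zeta'|\ge c_1|\xi||p|$, with $c_1>0$ independent of $r$.

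Fix $r$ so small that $\Gamma$ contains no nonzero covector $d(\xi\cdot q)$ over the set

$$\tau=0,\qquad q=0,\qquad\mu\le|p|\le2.$$

The same then holds over a neighbourhood of this set.

The inclusion in $\Gamma$ used only the cones of Lemma 3, so it applies to the rescalings of $\tilde E_u^*+\tilde E_s^*$ themselves. The dilates of the annulus by small $\theta\in\mu^{\mathbb Z}$ cover a punctured neighbourhood of $p=0$. Consequently the following holds at $\tau=0$ for all $\nu\ne\nu_0$ near $\nu_0$, and by symmetry near $-\nu_0$:

$$\text{for every }0\ne\xi\perp\nu\text{ there is an }i\text{ with }\xi(V_i)\ne0.\tag{14}$$

*Step 3. The other directions.* Let $\nu\ne\pm\nu_0$ and $0\neq\xi\perp\nu$. If $\gamma_\nu$ is closed, replace $Z$ by its periodization and integrate over one period in (13). Since $Z'$ jumps at $0$, there is a short segment of $\gamma_\nu$ near $o$, disjoint from $\gamma$, on which $Z\neq0$.

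In Fermi coordinates $(s,z)$ along this segment take $a=\epsilon\chi(s)\varphi(z/\epsilon)$. Here $\chi\geq0$ is a bump function, and $\varphi$ has compact support, with $\varphi(0)=0$ and $\langle\nabla\varphi(0),Z\rangle>0$. As $\epsilon\to0$, the gradient of $a$ stays bounded. It tends to $\chi\nabla\varphi(0)$ on the segment and to zero elsewhere. The geodesic crosses the segment transversally at only countably many times. By dominated convergence, (13) is nonzero for small $\epsilon$.

By compactness, finitely many such functions, added to the first group, give (14) for all $\nu\ne\pm\nu_0$. This completes the choice of the family.

*Step 4. An identity for $u_0$ and $v_0$.* Fix a large integer $N\ge n$. We use test functions $b(\tau,q)\in C_c^\infty$, supported in a sufficiently small fixed ball in $\tau$, such that

$$\int q^\kappa\, b(\tau,q)\,dq=0\quad\text{for all multi-indices }|\kappa|<N.$$

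Let $\mathsf w'$ be one of the forms $\mathsf w[f]$ or $\mathsf w_\theta$ of Step 2. Let $\chi$ range over a bounded set of smooth functions supported in $\mu\le|p|\le2$. Near $q=0$, the integral of $\chi\mathsf w'$ over $p$ has no wave front covector with $\zeta=0$. So it is uniformly smooth in $q$, with values in distributions of $\tau$. Taylor's formula gives, uniformly as $R\to\infty$,

$$\int b(\tau,Rq)\,\chi\,\mathsf w'\,d\tau=O(R^{-n-N}).\tag{15}$$

Let $\psi(p)$ equal $1$ for $|p|\le1$ and have compact support in $|p|<2$. For $f\in\mathcal F$ and $R\in\mu^{-\mathbb N}$ define

$$I_R(f,b)=\int b(\tau,q)\,\psi(p/R)\,\mathsf w[f]\,d\tau.$$

Rescaling and (15) give $I_R-I_{\mu R}=O(R^{2(n-k)-n-N})=O(R^{-1})$. Thus $I_R$ converges to a limit $I(f,b)$, uniformly in $f\in\mathcal F$. We claim that

$$I(v_0,b)=0.\tag{16}$$

Take $\theta_0\in\mu^{\mathbb N}$ small, and put $\chi=\psi(p/\theta_0)$ on $M$ near $\nu_0$. Since $W$ is even and $\pi_*W=0$,

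$$2\pi_*(\chi W)=-\pi_*\big((1-\chi-\chi\circ\sigma)W\big).$$

By Lemma 3 and (14), near $(0,o)$ the right side has no wave front covector with $\zeta=0$. So $\pi_*(\chi W)$ is smooth in $(t,q)$, with values in distributions of $\tau$. Restrict it to $t=0$, where $W=j\,dt\wedge\mathsf w$ with $j=1/dt(Y)$ and $j(0)=1$. We get

$$\int b(\tau,q/\epsilon)\,\psi(p/\theta_0)\,j\,\mathsf w\,d\tau=O(\epsilon^{n+N}).\tag{17}$$

For $\epsilon\in\mu^{\mathbb N}$ decompose

$$\psi(p/\theta_0)=\psi\big(p/(R\epsilon)\big)+\sum_{R\epsilon<\theta\le\theta_0}\big(\psi(p/\theta)-\psi(p/(\mu\theta))\big),$$

where $\theta$ runs over $\mu^{\mathbb N}$. By (15), the term with index $\theta$ contributes $O(\theta^{2(n-k)}(\epsilon/\theta)^{n+N})$ to (17). After division by $\epsilon^{2(n-k)}$, these terms sum to $O(R^{-1})$. By (11), the first term then tends to $I_R(v_0,b)$ as $\epsilon\to0$, and the right side of (17) tends to zero. Hence $I_R(v_0,b)=O(R^{-1})$, which proves (16).

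*Step 5. Linear changes of $v_0$.* Here the homoclinic loops act as in Brin's transitivity group [2]. Let $\mathcal G$ be the set of $E\in\mathcal E$ such that $I(E^*v_0,b)=0$ for all $b$. It is closed, is invariant under $\mu^{\mathbb Z}$, and contains the identity.

For $E\in\mathcal G$, the form $E^*f_{l,\theta}$ is a translate of $E^*v_0$. A translation in $y$ is a $\tau$-dependent translation in $(q,p)$. It preserves the moment conditions on $b$. By (15), the resulting change of the cutoff $\psi(p/R)$ contributes $O(R^{-1})$. Hence $I(E^*f_{l,\theta},b)=0$ for all $b$.

Let $\theta\to0$. By (12) and the uniform convergence of $I_R$, we get $B_lE\in\mathcal G$ whenever $B_lE\in\mathcal E$. Lemma 6 now gives, successively,

$$G\subset\mathcal G,\qquad B_0G\subset\mathcal G,\qquad GB_0G\subset\mathcal G.$$

Therefore $I(f,b)=0$ for all the averages

$$f=E_1^*\int_G\varphi(E)\,E^*v_0\,dE,\qquad\varphi\in C_c^\infty(G),\quad E_1\in G\cup B_0G.\tag{18}$$

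The group $G$ is transitive on $\mathbb R^n\setminus0$. So these forms and their Fourier transforms in $y$ are smooth away from the origin.

At $\tau=0$, let $F_\eta$ be the complex span of the values $\hat f(\eta)$ of the forms (18). We claim that

$$F_\eta=\eta\wedge\Lambda^{k-1}\mathbb C^n\qquad(\eta\ne0).\tag{19}$$

The inclusion $\subset$ holds because the $f$ are closed. A dilation-invariant polynomial form of degree $k\ge1$ is zero. By Lemma 8, $\hat v_0$ is therefore not supported at the origin. So the forms with $E_1\in G$ already span a nonzero subspace of $F_\eta$. This subspace and $F_\eta$ are both $G$-equivariant in $\eta$.

The module $\eta\wedge\Lambda^{k-1}\mathbb C^n\cong\Lambda^{k-1}(\mathbb C^n/\eta)$ is irreducible under the stabilizer $SO(n-1)$, unless $n-1=2(k-1)$. In that case $n\geq3$, and it is the sum of the two inequivalent eigenspaces of the Hodge star. If (19) failed, then for every $\eta$ the map $\mathbb R^n/\eta\to\mathbb R^n/B_0^T\eta$ induced by $B_0^T$ would carry one such eigenspace onto another.

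A map with this property is conformal: the products of its singular values over complementary sets of $k-1$ indices agree, so all its singular values agree. Taking for $\eta$ the singular vectors of $B_0^T$, we would find that $B_0$ is conformal. This proves (19).

*Step 6. Conclusion.* Take $f$ as in (18) and $b=\rho(\tau)b_0(q)$, and integrate first over $y$ in $I_R(f,b)$. On the support of $b_0$ we have $|y|\asymp|p|\asymp|x|$ for large $|x|$. There $\psi(p/R)f$ is a symbol of order at most $0$, uniformly in $R$. By the moment conditions, the $y$-integral and all its $x$-derivatives are $O((1+|x|)^{-N})$, uniformly in $R$ and $\tau$.

The form $u_0$ is tempered, uniformly in $\tau$. For large $N$ we may therefore let $R\to\infty$ for each $\tau$, and the limit is continuous in $\tau$. Since $\rho$ is arbitrary, the limit vanishes at $\tau=0$.

From now on $\tau=0$. Make a linear change in $y$ so that $\omega_0=\sum dx_i\wedge dy_i$. This preserves (19). The vertical space $\{q=0\}$ is a graph $x=Ay$. The quadratic form $y\cdot Ay$ is definite, because up to sign and a linear change of variable it is $U^+-U^-$. After a linear change in $b_0$, our identity reads

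$$\int u_0(x)\cdot\Big(\int b_0(x-Ay)f(y)\,dy\Big)dx=0.$$

It holds for $b_0=\Delta^Nb_1$ with $b_1\in C_c^\infty$, and by continuity for all Schwartz functions $b_1$. Taking $\hat b_1$ compactly supported away from the origin, we obtain

$$\hat u_0(\xi)\cdot\hat f(-A^T\xi)=0\qquad(\xi\ne0).$$

By (19), finitely many $\hat f$ form a smooth local frame of $\eta\wedge\Lambda^{k-1}\mathbb C^n$. Hence $\iota_{A^T\xi}\hat u_0=0$. Also $\xi\wedge\hat u_0=0$, because $u_0$ is closed. Together these give

$$(\xi\cdot A^T\xi)\,\hat u_0=0\qquad(\xi\neq0).$$

So $\hat u_0$ is supported at the origin. Then $u_0$ is a dilation-invariant polynomial form of degree $k\ge1$, and $u_0=0$. This contradicts Lemma 8 and proves Theorem 2. Theorem 1 follows from Lemma 1. ∎
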